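\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, enumerate}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\mathbin{\overline{\otimes}}}
\newcommand{\Alg}{\operatorname{Alg}}
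\newcommand{\Lat}{\operatorname{Lat}}
\newcommand{\spr}{\operatorname{spr}}
\newcommand{\sca}[1]{\langle #1\rangle}
\newcommand{\nor}[1]{\Vert #1\Vert}

\begin{document}

\title[Commutative Subspace Lattices Are Attainable]{Commutative Subspace Lattices Are Attainable: Invariant Subspaces and the Bicommutant Property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cL$ be any commutative subspace lattice on a separable Hilbert space $\cH$.
We construct a quasinilpotent operator $T$ on $\cH\otimes\ell^2$ whose invariant projections are exactly the $P\otimes I$ with $P\in\cL$.
Thus every CSL algebra, after tensoring with $\B(\ell^2)$, is the reflexive cover of a singly generated algebra.
In addition the w*-closed algebra generated by $T$ is maximal abelian, and so it has the bicommutant property.
The operator is found inside a stabilized covariant representation of a semicrossed product over the free semigroup.
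\end{abstract}

\maketitle

\section{Introduction}

Reflexivity asks how much of an operator algebra is remembered by its invariant subspaces.
The inverse problem asks which lattices of invariant subspaces can occur, and its classical form concerns one operator.
A lattice is called \emph{attainable} if it is isomorphic to $\Lat T$ for an operator $T$ on a separable Hilbert space \cite{RR73, Ros70}.
The invariant subspace problem is the case of the two-element lattice, with the space required to be infinite dimensional.

For algebras the fundamental result is due to Arveson \cite{Arv74}.
A \emph{commutative subspace lattice} (CSL) is a strongly closed lattice of commuting projections that contains $0$ and $I$, and Arveson proved that every separably acting CSL is the lattice of an algebra.
For single operators, progress came one family of lattices at a time.
The Volterra operator and the Donoghue shifts \cite{Don57} have totally ordered lattices, and Rosenthal \cite{Ros70} built further examples from these.
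The chain $\omega+\omega+1$ was attained by Harrison-Longstaff \cite{HL80}, the completed chain of integers by Domar \cite{Dom81}, and countable complete chains by Barr\'ia-Davidson \cite{BD84}.

The subject changed in 2026.
Following the negative solution of the hyperinvariant subspace problem by OpenAI \cite{OAI26}, an operator with no non-trivial invariant subspaces was constructed by Claude \cite{Cla26}; see the accounts of Badea \cite{Bad26} and Tao \cite{Tao26}.
Quasinilpotent examples are given by Badea \cite{Bad26} and Kmita-Lizama \cite{KL26}.
Tomar used \cite{Cla26} to attain several finite lattices, including finite chains with infinite dimensional gaps and the pentagon; see \cite[Section 1.1]{Tao26}.

We show that, once infinite multiplicity is allowed, the algebra in Arveson's theorem can always be replaced by one operator.
We also determine the commutant of that operator.
We write $\W(T)$ for the unital w*-closed algebra generated by $T$.

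\begin{theorem}[Theorem \ref{T:csl}]\label{T:A}
Let $\cL$ be a commutative subspace lattice on a separable Hilbert space $\cH$.
Then there is a quasinilpotent $T\in\B(\cH\otimes\ell^2)$ such that
\[
\Lat T=\{P\otimes I\mid P\in\cL\}\qquad\text{and}\qquad \{T\}'=\{T\}''=\W(T).
\]
\end{theorem}

There is no hypothesis of finite width, complete distributivity, compactness or synthesis.
In particular $\Alg\cL$ need not contain a non-zero compact operator.
The trivial lattice gives back the theorem of \cite{Cla26}, now with the commutant identified.
At the other extreme, the abstract lattice of one operator can encode an arbitrary ergodic transformation up to conjugacy (Corollary \ref{C:conj}).
An intrinsic sufficient condition for attainability is given in Corollary \ref{C:val}.

We obtain Theorem \ref{T:A} from a statement about semicrossed products.

\begin{theorem}[Theorem \ref{T:bicom}, Theorem \ref{T:lat}]\label{T:B}
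Let $\A$ be the w*-closed algebra generated by a maximal abelian selfadjoint algebra on a separable Hilbert space and countably many unitaries that normalize it.
Then there is a quasinilpotent $T\in\A\wt\B(\ell^2)$ with $\Lat T=\Lat(\A\wt\B(\ell^2))$ and $\{T\}'=\W(T)$.
\end{theorem}

Our starting point is the work of Bickerton-Kakariadis \cite{BK17} on the Fock representation of such dynamics.
For two or more unitaries they show that every w*-closed subalgebra of the w*-semicrossed product is reflexive, and this persists after tensoring with $\B(\ell^2)$.
Hence in the Fock representation the invariant subspaces distinguish any two unital w*-closed subalgebras.
In the representation of Theorem \ref{T:B} they do not even distinguish the whole algebra from a singly generated one.

The skeleton of the construction comes from \cite{Cla26}, as presented in \cite{Bad26}.
One forms a limit of nilpotent operators, and at each step the space is embedded diagonally in two copies of itself.
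Polynomials act almost independently on the two copies, while a weak link joins them into one Jordan chain.
In \cite{Cla26} the steps are finite dimensional, so compactness controls all the polynomials that will be needed later.
Our steps are infinite dimensional, and the links must follow the dynamics.
Direct links along several unitaries would merge infinitely many fibres of the underlying measure space.

Two devices deal with this.
First, each step carries an infinite dimensional commutative algebra, consisting of measurable fields of polynomials.
The whole algebra is passed to the next step, although only finitely many of its elements are turned into actual polynomials at a time.
Secondly, before linking we replace every fibre by several almost parallel duplicates, one for each link in which it takes part.
The duplicates differ only in auxiliary directions on which the old nilpotent fields are almost zero.
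The new operator is then again similar to a field of Jordan blocks of a fixed size.
No amenability of the dynamics is required.

Section \ref{S:pre} gives a dynamical model for an arbitrary CSL and two lemmas on matrices.
The operator is constructed in Section \ref{S:dyn}.
Its commutant is computed in Section \ref{S:bicom} and its lattice in Section \ref{S:lat}.
No result from the 2026 papers is assumed in the proofs.

\section{Preliminaries}\label{S:pre}

Hilbert spaces are complex and separable, and we identify subspaces with their projections.
Measurable sets are taken modulo null sets.
We write $\spr(A)$ for the spectral radius of $A$, and $[q]=\{1,\dots,q\}$.
The Jordan block $J_k$ acts on $\bC^k$ by $J_ke_i=e_{i+1}$ for $i<k$ and $J_ke_k=0$.
For $a=\sum_{l<k}a_lJ_k^l\in\bC[J_k]$ we have $|a_l|\leq\nor{a}$ and $|a_0|=\spr(a)$.

\subsection{Commutative subspace lattices}

The next proposition is a dynamical form of Arveson's description of a CSL by measures on the graph of an order \cite{Arv74}.

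\begin{proposition}\label{P:model}
Let $\cL$ be a CSL on a non-zero Hilbert space.
There are a standard probability space $\Omega$ and unitaries $u_1,u_2$ on $L^2(\Omega)$ that normalize $L^\infty(\Omega)$, such that $\cL\otimes I_{\ell^2}$ is unitarily equivalent to $\Lat(L^\infty(\Omega)\cup\{u_1,u_2\})\otimes I_{\ell^2}$.
\end{proposition}

\begin{proof}
Apply the spectral theorem to a strongly dense sequence in $\cL$.
This identifies $\cL''$ with $L^\infty(X,\mu)$, where $X=\{0,1\}^{\mathbb{N}}$.
It identifies $\cL$ with a closed sublattice $\mathfrak{L}$ of the measure algebra, in which the sets $\{x\mid x_i=1\}$ are dense.
Order $X$ coordinatewise.
Every increasing set that depends on finitely many coordinates is then in $\mathfrak{L}$.

Call a probability measure $\sigma$ on $X\times X$ a \emph{coupling} if it is carried by $\{(x,x')\mid x\leq x'\}$ and its marginals are absolutely continuous with respect to $\mu$.
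For such $\sigma$ the function $E\mapsto\sigma(E\times E^c)$ is continuous on the measure algebra.
It vanishes on the sets $\{x\mid x_i=1\}$, and hence on $\mathfrak{L}$.

Let $E\notin\mathfrak{L}$.
Consider the cone of finite sums $f=c+\sum_i c_i1_{F_i}$ with $c\in\mathbb{R}$, $c_i\geq0$ and $F_i\in\mathfrak{L}$.
For such $f$ the set $\{f>1/2\}$ is in $\mathfrak{L}$, and so $1_E$ is not in the $L^2$-closure of the cone.
Separation gives a real $h\in L^2(\mu)$ with
\[
\int h\,d\mu=0,\qquad \int_Fh\,d\mu\geq0\ \text{ for all }F\in\mathfrak{L},\qquad \int_Eh\,d\mu<0.
\]
Normalize so that $h_-\mu$ and $h_+\mu$ are probability measures.
By Strassen's theorem \cite{Str65}, two probability measures on a finite poset are the marginals of a measure carried by the order, provided that the first is at most the second on every increasing set.
Applying this to $\{0,1\}^n$ and taking a weak limit gives a coupling $\sigma$ with marginals $h_-\mu$ and $h_+\mu$.
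It satisfies $\sigma(E\times E^c)\geq-\int_Eh\,d\mu>0$.

The measure algebra is separable, so countably many couplings detect all $E\notin\mathfrak{L}$.
Average them, together with the diagonal copy of $\mu$, using positive weights.
We obtain one coupling $\sigma$, with marginals $\sigma_1,\sigma_2$ equivalent to $\mu$, such that $\mathfrak{L}=\{E\mid\sigma(E\times E^c)=0\}$.

Let $\Omega=X\times[0,1]$ with the measure $\mu\times dt$.
The two projections of $(X\times X\times[0,1],\sigma\times dt)$ onto $X$ have non-atomic conditional measures.
By Rokhlin's theorem \cite{Rok49} such a factor map is isomorphic to the projection from a product with $[0,1]$.
So for $i=1,2$ there is an isomorphism $\Theta_i$ onto $(\Omega,\sigma_i\times dt)$ whose first coordinate is the $i$-th projection.
Then $\theta_1=\Theta_2\Theta_1^{-1}$ is a non-singular automorphism of $\Omega$, and it maps $E\times[0,1]$ into itself if and only if $\sigma(E\times E^c)=0$.
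Let $\theta_2$ be an irrational rotation of the second coordinate.
It maps a set into itself if and only if the set has the form $E\times[0,1]$.

The unitaries $u_1,u_2$ induced by $\theta_1,\theta_2$ therefore give the lattice $\{E\times[0,1]\mid E\in\mathfrak{L}\}$.
Finally, any two faithful normal representations of $L^\infty(X,\mu)$ on separable spaces have unitarily equivalent infinite ampliations.
\end{proof}

\subsection{Nilpotent matrices}

The first lemma lets one polynomial take independent values on many copies of a Jordan block.
It plays the role of the perturbation step of \cite{Cla26, Bad26}.
Its proof uses functions of long Jordan blocks, in the spirit of Herrero's approximation of normal operators by nilpotents \cite{Her74}.
For a tuple $\ba=(a_{s,\pm})_{s\in[q]}$ in $\bC[J_k]^{2q}$ we write $\nor{\ba}$ and $\spr(\ba)$ for the largest norm and the largest spectral radius of its entries.

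\begin{lemma}\label{L:sep}
Let $k,q\geq1$ and $\delta>0$.
There are $N\geq k$, matrices $c_1,\dots,c_q$ on $\bC^N\oplus\bC^N$, and linear maps $\ba\mapsto p_\ba\in\zeta\bC[\zeta]$ and $\ba\mapsto z_{s,\pm}(\ba)\in M_{N-k}$ on $\bC[J_k]^{2q}$, such that for all $s$ and $\ba$:
\begin{enumerate}[\upshape(i)]
\item $c_s$ is similar to $J_{2N}$ and leaves $0\oplus\bC^N$ invariant;
\item $\nor{c_s-(J_k\oplus0)\oplus(J_k\oplus0)}\leq\delta$;
\item $\nor{p_\ba(c_s)-(a_{s,-}\oplus z_{s,-}(\ba))\oplus(a_{s,+}\oplus z_{s,+}(\ba))}\leq\delta\nor{\ba}$;
\item $\nor{z_{s,\pm}(\ba)}\leq\spr(\ba)+\delta\nor{\ba}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $i$ range over the $2q$ indices $(s,\pm)$ and write $a_i=\sum_la_{i,l}J_k^l$.
Fix $\eta\in(0,1)$ with $(k+3)\eta<\delta$, and distinct points $\lambda_i\in(0,\eta)$.
Choose smooth functions $0\leq h_i\leq1$ with disjoint supports in $(0,\eta)$ such that $h_i=1$ near $\lambda_i$.
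On $[0,\eta]$ we have
\[
\Big|\sum_{i,l}a_{i,l}\,h_i(\zeta)(\zeta-\lambda_i)^l\Big|\leq\spr(\ba)+k\eta\nor{\ba}.
\]
Approximate each $h_i(\zeta)(\zeta-\lambda_i)^l$ by a polynomial in $C^k[0,\eta]$.
By Hermite interpolation we may keep its value at $0$ and its derivatives of order less than $k$ at all the chosen points.
This gives a linear map $\ba\mapsto p_\ba\in\zeta\bC[\zeta]$ and a convex open set $U$, with $[0,\eta]\subseteq U\subseteq\{|\zeta|<2\eta\}$, such that
\[
p_\ba(\lambda_i+J_k)=a_i\qquad\text{and}\qquad\sup_U|p_\ba|\leq\spr(\ba)+(k+2)\eta\nor{\ba}.
\]

Let $\chi$ be a conformal map of the unit disc onto $U$ with $\chi(0)=0$, and set $\psi_i(\zeta)=\chi(\chi^{-1}(\lambda_i)\zeta)$.
Then $\psi_i$ is analytic near the closed disc, $\psi_i(0)=0$ and $\psi_i(1)=\lambda_i$.
The matrix $g_i=\psi_i(J_n)$ is nilpotent, and von Neumann's inequality gives $\nor{p(g_i)}\leq\sup_U|p|$ for every polynomial $p$.

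Let $e=n^{-1/2}(1,\dots,1)\in\bC^n$, so that $\nor{(J_n-1)e}=\nor{(J_n^*-1)e}=n^{-1/2}$.
Let $g_i'$ be the compression of $g_i$ to $e^\perp$.
Since $\zeta-1$ divides $\psi_i-\lambda_i$, we get $\nor{g_i-\lambda_i\oplus g_i'}\to0$ as $n\to\infty$.
Put $N=kn$, identify $\bC^k$ with $\bC^k\otimes e\subseteq\bC^k\otimes\bC^n$, and define
\[
b_i=I_k\otimes g_i+J_k\otimes ee^*\qquad\text{and}\qquad z_i(\ba)=I_k\otimes p_\ba(g_i').
\]
The matrix $b_i$ is block triangular with nilpotent diagonal blocks, so it is nilpotent.
Also $\nor{b_i-J_k\oplus0}\leq2\eta<\delta$, and $\nor{b_i-(\lambda_i+J_k)\oplus(I_k\otimes g_i')}\to0$.
The $p_\ba$ lie in a finite dimensional space that does not depend on $n$.
Hence for large $n$ we obtain (iv), together with $\nor{p_\ba(b_i)-a_i\oplus z_i(\ba)}\leq\delta\nor{\ba}/2$.

Choose bases in which $b_{s,-}$ and $b_{s,+}$ are strictly lower triangular, and concatenate them in this order.
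Let $c_s$ be $b_{s,-}\oplus b_{s,+}$ plus a small multiple of $J_{2N}$ in this basis, chosen so that no entry of the first subdiagonal vanishes.
Then (i) holds, and (ii) and (iii) hold when the multiple is small enough.
\end{proof}

\begin{lemma}\label{L:chain}
Let $c$ act on $\bC^N\oplus\bC^N$, be similar to $J_{2N}$, and leave $0\oplus\bC^N$ invariant.
For every $\delta>0$ there is a $C$ such that
\[
\nor{\xi_-}\nor{\eta_+}\leq\delta\nor{\xi}\nor{\eta}+C\sum_{l=1}^{2N}|\sca{c^l\xi,\eta}|
\]
for all $\xi=(\xi_-,\xi_+)$ and $\eta=(\eta_-,\eta_+)$.
\end{lemma}

\begin{proof}
The invariant subspaces of $c$ form a chain.
If $\xi_-\neq0$ then $\bC[c]\xi$ contains $0\oplus\bC^N$ properly.
Its invariant subspace $c\,\bC[c]\xi$ has codimension one, so it still contains $0\oplus\bC^N$.
Thus the sum is positive whenever $\xi_-$ and $\eta_+$ are non-zero.
It is therefore bounded below on the compact set of pairs of unit vectors with $\nor{\xi_-}\nor{\eta_+}\geq\delta$.
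\end{proof}

\section{Dynamical systems}\label{S:dyn}

Until Theorem \ref{T:lat} we fix a standard probability space $\Omega$, the space $\cH=L^2(\Omega)$, and $d\leq\infty$ unitaries $u_i$ that normalize $L^\infty(\Omega)$.
They satisfy the covariance relations $fu_i=u_i\alpha_i(f)$, where $\alpha_i(f)=u_i^*fu_i$.
Hence
\[
\cP=\operatorname{span}\{u_wf\mid w\in\bF_+^d,\ f\in L^\infty(\Omega)\}
\]
is a unital algebra.
Its w*-closure is the algebra $\A$ of Theorem \ref{T:B}.
For finite dimensional Hilbert spaces $V$ and $W$, an operator $\cH\otimes V\to\cH\otimes W$ is a \emph{$\cP$-matrix} if it lies in $\cP\otimes\B(V,W)$.
The $u_i^*$ need not be in $\A$, so we have to keep track of inverses.

\subsection{Blocks}

\begin{definition}
A \emph{block} is a finite dimensional Hilbert space $V$ together with an invertible operator
\[
\Phi\colon\cH\otimes V\to\cH\otimes\bC^m\otimes\bC^k=L^2(Y)\otimes\bC^k,\qquad Y=\Omega\times[m],
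\]
such that $\Phi$ and $\Phi^{-1}$ are $\cP$-matrices.
The elements of $L^\infty(Y)\otimes\bC[J_k]$ are called \emph{fields}.
To the block we associate
\[
t=\Phi^{-1}(I\otimes J_k)\Phi,\qquad \cC=\Phi^{-1}\big(L^\infty(Y)\otimes\bC[J_k]\big)\Phi,\qquad \N=t\,\cC,
\]
and the function
\[
\varrho(x,y)=\sup\{|\sca{Ax,y}|\mid A\in\N,\ \nor{A}\leq1\}\qquad\text{for }x,y\in\cH\otimes V.
\]
\end{definition}

The algebra $\cC$ is commutative and the elements of $\N$ are nilpotent.
The function $\varrho$ is modelled on the ``reach'' of \cite{Tao26}, but $\N$ is in general much larger than the algebra generated by $t$.

\begin{lemma}\label{L:dist}
For every block there is a $\gamma\geq1$ such that every $X\in\B(\cH\otimes V)$ is within
$\gamma\sup\{\nor{XA-AX}\mid A\in\cC,\ \nor{A}\leq1\}$
of an element of $\cC$.
\end{lemma}

\begin{proof}
A similarity only changes $\gamma$, so assume that $\Phi=I$.
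Let $\beta$ be the supremum.
Averaging $X$ over the abelian group of unitaries in $L^\infty(Y)\otimes I$ gives $X'\in L^\infty(Y)\otimes M_k$ with $\nor{X-X'}\leq\beta$ and $\nor{[X',I\otimes J_k]}\leq\beta$.
Let $\Pi$ be a linear projection of $M_k$ onto $\bC[J_k]=\{J_k\}'$.
There is a constant $C$ with $\nor{x-\Pi x}\leq C\nor{[x,J_k]}$ on $M_k$.
Now apply $\Pi$ pointwise to $X'$.
\end{proof}

\subsection{The inductive step}

Let $V'=V\oplus V\oplus W$.
We write $x=(x_-,x_+,x_0)$ for the vectors of $\cH\otimes V'$.
An operator $A'$ on $\cH\otimes V'$ is an \emph{$\eps$-lift} of a pair $(A_-,A_+)$ of operators on $\cH\otimes V$ if there is a $Z$ on $\cH\otimes W$ with
\[
\nor{A'-A_-\oplus A_+\oplus Z}\leq\eps\max_\pm\nor{A_\pm}\qquad\text{and}\qquad\nor{Z}\leq\max_\pm\spr(A_\pm).
\]
In this case $\nor{A'}\leq(1+\eps)\max_\pm\nor{A_\pm}$.
Moreover $Z=0$ when $A_-$ and $A_+$ are nilpotent.

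\begin{proposition}\label{P:step}
Let $(V,\Phi)$ be a block, $B$ a $\cP$-matrix on $\cH\otimes V$, $\F$ a finite subset of $\cC$, and $0<\eps\leq1$.
Then there is a block $(V',\Phi')$ with $V'=V\oplus V\oplus W$ whose data $t',\N',\varrho'$ satisfy:
\begin{enumerate}[\upshape(i)]
\item $\nor{t'-t\oplus t\oplus0}\leq\eps$;
\item every pair of elements of $\cC$ has an $\eps$-lift in $\N'$;
\item for every $A\in\F$ there is a polynomial $p$ with $p(0)=0$ such that $p(t')$ is an $\eps$-lift of $(A,A)$;
\item there is a constant $C$ such that
\[
|\sca{Bx_-,y_+}|\leq\eps\nor{x}\nor{y}+C\varrho'(x,y)\qquad\text{for all }x,y\in\cH\otimes V'.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Put $\M=L^2(Y)\otimes\bC^k$ and $L=\nor{\Phi}\nor{\Phi^{-1}}$.
The algebra $M_m$ is spanned by products of powers of the cyclic shift with diagonal matrices.
Hence we can write
\begin{equation}\label{eq:B}
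\Phi B\Phi^{-1}=\sum_{j=0}^Rv_jB_j\qquad\text{with }B_j\in L^\infty(Y)\otimes M_k,
\end{equation}
where $v_0=I$ and each $v_j$ is the tensor product of some $u_w$, a power of the cyclic shift on $\bC^m$, and $I_k$.
Each $v_j$ is a unitary $\cP$-matrix, and $v_j^*av_j$ is a field whenever $a$ is.

\smallskip
\noindent$\bullet$ \textbf{Duplicating the fibres.}
Let $\tau=\eps/(4kL)$ and $\Delta=I\otimes\operatorname{diag}(1,\tau,\dots,\tau^{k-1})$.
Conjugation by $\Delta$ multiplies $I\otimes J_k$ by $\tau$, so every field $a$ satisfies
\begin{equation}\label{eq:Delta}
\nor{\Delta a\Delta^{-1}}\leq\spr(a)+k\tau\nor{a}.
\end{equation}
For $\kappa>0$ define $\Psi_\pm\colon(\cH\otimes V)\oplus\M^R\to\M^{R+1}$ by
\begin{align*}
\Psi_-(x,g_1,\dots,g_R)&=(\Phi x,\ \Phi x+\kappa\Delta^{-1}g_1,\ \dots,\ \Phi x+\kappa\Delta^{-1}g_R),\\
\Psi_+^{-1}(\xi_0,\dots,\xi_R)&=\Big(\Phi^{-1}\sum_{j=0}^Rv_j\xi_j,\ \kappa\Delta\xi_1,\ \dots,\ \kappa\Delta\xi_R\Big).
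\end{align*}
These systems are triangular, and solving them requires only the inverses of $\Phi$, $\Delta$ and $v_0=I$.
Thus $\Psi_\pm$ and $\Psi_\pm^{-1}$ are all $\cP$-matrices.

Identify $\M^{R+1}$ with $L^2(Y')\otimes\bC^k$, where $Y'=Y\times\{0,\dots,R\}$.
For $A=\Phi^{-1}a\Phi\in\cC$ define fields over $Y'$ by
\[
\pi_-(A)=\bigoplus_{j=0}^Ra\qquad\text{and}\qquad\pi_+(A)=\bigoplus_{j=0}^Rv_j^*av_j.
\]
They have norm at most $L\nor{A}$ and spectral radius $\spr(A)$.
Substitution in the definitions gives
\begin{equation}\label{eq:dup}
\Psi_\pm^{-1}\pi_\pm(A)\Psi_\pm=A\oplus Z_\pm(A),
\end{equation}
where $Z_-(A)=\bigoplus_{j\geq1}\Delta a\Delta^{-1}$ and $Z_+(A)=\bigoplus_{j\geq1}\Delta v_j^*av_j\Delta^{-1}$.
These do not depend on $\kappa$.
We have $\nor{Z_\pm(t)}\leq\tau$, and \eqref{eq:Delta} gives
\begin{equation}\label{eq:Z}
\nor{Z_\pm(A)}\leq\spr(A)+\tfrac{\eps}{4}\nor{A}.
\end{equation}

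Let $\tilde x=(x,g)$ and $\tilde y=(y,g')$ be in $(\cH\otimes V)\oplus\M^R$, and set $g_0=g_0'=0$.
The $j$-th components of $\Psi_-\tilde x$ and $(\Psi_+^{-1})^*\tilde y$ are
\[
\Phi x+\kappa\Delta^{-1}g_j\qquad\text{and}\qquad v_j^*(\Phi^{-1})^*y+\kappa\Delta g_j'.
\]
By \eqref{eq:B} we have $\sca{Bx,y}=\sum_j\sca{B_j\Phi x,v_j^*(\Phi^{-1})^*y}$.
So, with $\beta=\max_j\nor{B_j}$, we can fix $\kappa$ so small that
\begin{equation}\label{eq:overlap}
|\sca{Bx,y}|\leq\tfrac{\eps}{2}\nor{\tilde x}\nor{\tilde y}+\beta\int_{Y'}\nor{(\Psi_-\tilde x)(\omega)}\,\nor{((\Psi_+^{-1})^*\tilde y)(\omega)}\,d\omega
\end{equation}
for all $\tilde x$ and $\tilde y$.

\smallskip
\noindent$\bullet$ \textbf{The new block.}
Set
\[
K=\max\{1,\nor{\Psi_-},\nor{\Psi_+}\}\cdot\max\{1,\nor{\Psi_-^{-1}},\nor{\Psi_+^{-1}}\}\qquad\text{and}\qquad\delta=\frac{\eps}{4KL}.
\]
Choose a measurable partition $Y_1',\dots,Y_q'$ of $Y'$ with the following property.
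For every $A\in\F$, on each $Y_s'$ each of the fields $\pi_\pm(A)$ stays within $\delta\nor{A}$ of one of its essential values.
Apply Lemma \ref{L:sep} to $k$, $q$ and $\delta$, and let $c(\omega)=c_s$ for $\omega\in Y_s'$.

Define $V'$ by
\[
\cH\otimes V'=\bigoplus_\pm\Big[(\cH\otimes V)\oplus\M^R\oplus\big(L^2(Y')\otimes\bC^{N-k}\big)\Big],
\]
and reorder the summands so that $V'=V\oplus V\oplus W$.
Let
\[
\Psi=(\Psi_-\oplus I)\oplus(\Psi_+\oplus I)\colon\cH\otimes V'\to L^2(Y')\otimes(\bC^N\oplus\bC^N).
\]
Then $\nor{\Psi}\nor{\Psi^{-1}}\leq K$, whatever the value of $N$.
By Lemma \ref{L:sep}(i) there is a simple function $G$ on $Y'$, with invertible matrix values, such that $GcG^{-1}=I\otimes J_{2N}$.
Thus $\Phi'=G\Psi$ defines a block.
For this block $t'=\Psi^{-1}c\Psi$, and $\N'$ consists of the operators $\Psi^{-1}(\sum_{l=1}^{2N}f_lc^l)\Psi$ with $f_l\in L^\infty(Y')$.

\smallskip
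\noindent$\bullet$ \textbf{Items (i), (ii) and (iii).}
Since $\pi_\pm(t)=I\otimes J_k$, Lemma \ref{L:sep}(ii) and \eqref{eq:dup} give
\[
\nor{t'-t\oplus t\oplus0}\leq K\delta+\tau\leq\eps.
\]

For (ii) we may assume that $\max_\pm\nor{A_\pm}=1$.
Put $r=\max_\pm\spr(A_\pm)$.
For $\omega\in Y_s'$ let $\ba(\omega)$ have the entries $\pi_\pm(A_\pm)(\omega)$ at the indices $(s,\pm)$, and zero elsewhere.
Then $\nor{\ba(\omega)}\leq L$ and $\spr(\ba(\omega))\leq r$ almost everywhere.
The coefficients of $p_{\ba(\omega)}$ are bounded measurable functions of $\omega$, by linearity.
Hence
\[
A'=\Psi^{-1}\big(\omega\mapsto p_{\ba(\omega)}(c(\omega))\big)\Psi\in\N'.
\]
By Lemma \ref{L:sep}(iii) and \eqref{eq:dup}, $A'$ is within $KL\delta=\eps/4$ of an operator $A_-\oplus A_+\oplus Z_0$.
By Lemma \ref{L:sep}(iv) and \eqref{eq:Z} we have $\nor{Z_0}\leq r+\eps/4$.
Rescaling $Z_0$ to have norm at most $r$ costs another $\eps/4$.
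So $A'$ is an $\eps$-lift.

For (iii) use a single tuple $\ba$, whose entry at $(s,\pm)$ is the chosen essential value of $\pi_\pm(A)$ on $Y_s'$.
The same computation applies to $p_\ba(t')=\Psi^{-1}p_\ba(c)\Psi$, with an additional error of at most $K\delta\nor{A}\leq\eps\nor{A}/4$.

\smallskip
\noindent$\bullet$ \textbf{Item (iv).}
For $x,y\in\cH\otimes V'$ let $\xi=\Psi x$ and $\eta=(\Psi^{-1})^*y$.
These are functions on $Y'$ with values in $\bC^N\oplus\bC^N$, and $\int\nor{\xi(\omega)}\nor{\eta(\omega)}\,d\omega\leq K\nor{x}\nor{y}$.
From \eqref{eq:overlap} we get
\[
|\sca{Bx_-,y_+}|\leq\tfrac{\eps}{2}\nor{x}\nor{y}+\beta\int_{Y'}\nor{\xi_-(\omega)}\nor{\eta_+(\omega)}\,d\omega.
\]
Apply Lemma \ref{L:chain} to $c_1,\dots,c_q$ with a tolerance $\delta'$ such that $\beta K\delta'\leq\eps/2$.
This gives a constant $C'$ with
\[
|\sca{Bx_-,y_+}|\leq\eps\nor{x}\nor{y}+C'\sum_{l=1}^{2N}\int_{Y'}|\sca{c(\omega)^l\xi(\omega),\eta(\omega)}|\,d\omega.
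\]
The $l$-th integral equals $\sca{\Psi^{-1}f_lc^l\Psi x,y}$ for some unimodular $f_l\in L^\infty(Y')$.
It is therefore at most $K\nor{c}^l\varrho'(x,y)$, which proves (iv).
\end{proof}

\subsection{The limit operator}

We construct blocks $(V_n,\Phi_n)$, with data $k_n,t_n,\cC_n,\N_n,\varrho_n$ and with constants $\gamma_n$ from Lemma \ref{L:dist}.
We start from $V_0=\bC$ and $\Phi_0=I$, so that $t_0=0$.
The block with index $n+1$ is obtained by applying Proposition \ref{P:step} to the $n$-th block with inputs $B_n$, $\F_n$ and $\eps_n$.
We call this \emph{step $n$}, and write $C_n$ for the constant it produces in item (iv).
We regard $V_n$ as a subspace of $V_{n+1}$ through the isometry
\[
\xi\mapsto\tfrac{1}{\sqrt2}(\xi,\xi,0).
\]
The inputs are chosen as follows.

\smallskip
\noindent$\bullet$ \textbf{The operators $B_n$.}
Once $V_l$ is known, choose a sequence $(B_{l,i})_{i\geq0}$ of $\cP$-matrices whose span is w*-dense in $\A\otimes\B(V_l)$.
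We extend them by zero on the orthogonal complement of $\cH\otimes V_l$.
Fix in advance a sequence $(l_n,i_n)$ with $l_n\leq n$ that takes every value $(l,i)$ infinitely often.
Put $B_n=B_{l_n,i_n}$.

\smallskip
\noindent$\bullet$ \textbf{The sets $\F_n$.}
Once the $n$-th block is known, choose a sequence $(A_{n,i})_{i\geq0}$ of contractions in $\cC_n$ that contains strongly dense subsets of the unit balls of $\cC_n$ and of $\N_n$.
Put $A_{n,i}^{(n)}=A_{n,i}$.
For $n\leq l\leq n+i$ let $A_{n,i}^{(l+1)}\in\N_{l+1}$ be an $\eps_l$-lift of $(A_{n,i}^{(l)},A_{n,i}^{(l)})$.
We take $\F_l=\{A_{n,l-n}^{(l)}\mid 0\leq n\leq l\}$.
The last of these lifts can then be chosen in the form
\[
A_{n,i}^{(n+i+1)}=p_{n,i}(t_{n+i+1})\qquad\text{with }p_{n,i}(0)=0.
\]

\smallskip
\noindent$\bullet$ \textbf{The numbers $\eps_n$.}
For $p=\sum_jp_j\zeta^j$ let $\Lambda(p)=\sum_jj|p_j|$.
Then $\nor{p(S)-p(S')}\leq\Lambda(p)\nor{S-S'}$ for contractions $S$ and $S'$.
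Choose $\eps_n>0$ so that
\begin{equation}\label{eq:eps1}
\gamma_n\eps_n\leq2^{-n-2}\qquad\text{and}\qquad2k_n\eps_n\leq2^{-nk_n}.
\end{equation}
For $n\geq1$ we also require that
\begin{equation}\label{eq:eps2}
2\eps_n\leq\eps_{n-1},\qquad C_{n-1}\eps_n\leq\eps_{n-1},\qquad2\Lambda(p)\eps_n\leq\eps_{n-1},
\end{equation}
where $p$ ranges over the finitely many polynomials chosen in step $n-1$.
In particular $\sum_{l\geq n}\eps_l\leq2\eps_n\leq1/2$ and $\prod_l(1+\eps_l)\leq2$.

\smallskip
The completion $V_\infty$ of $\bigcup_nV_n$ is infinite dimensional, and we identify it with $\ell^2$.
Let $P_n$ be the projection of $\cH\otimes V_\infty$ onto $\cH\otimes V_n$.
For $A\in\B(\cH\otimes V_n)$, the subspace $\cH\otimes V_n$ of $\cH\otimes V_{n+1}$ reduces $A\oplus A\oplus0$, and the restriction is $A$.
Iterating $A\mapsto A\oplus A\oplus0$ therefore defines an operator $\wh A$ on $\cH\otimes V_\infty$ that commutes with $P_l$ for all $l\geq n$.
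The map $A\mapsto\wh A$ is the tensor product of the identity on $\B(\cH)$ with a faithful $*$-representation of $\B(V_n)$.
So it is isometric and normal, and it takes $\cP$-matrices into $\A\wt\B(\ell^2)$.

Proposition \ref{P:step}(i) gives $\nor{\wh t_{n+1}-\wh t_n}\leq\eps_n$.
We define
\[
T=\lim_n\wh t_n\in\A\wt\B(\ell^2).
\]
The operators $T$ and $\wh t_n$ are contractions, and $\nor{T-\wh t_n}\leq2\eps_n$.
Since $t_n^{k_n}=0$, condition \eqref{eq:eps1} gives $\nor{T^{k_n}}\leq2^{-nk_n}$.
Hence $T$ is quasinilpotent, as in \cite{Bad26}.

The next proposition shows that $\W(T)$ sees all the fields at every level.

\begin{proposition}\label{P:fields}
For every contraction $A\in\cC_n$ there is an $S\in\W(T)$ with $\nor{S}\leq3$ and
\[
\nor{(S-\wh A)P_n}\leq5\eps_n,\qquad\nor{P_n(S-\wh A)}\leq5\eps_n.
\]
If $A\in\N_n$ then we can arrange that $\nor{S-\wh A}\leq5\eps_n$.
\end{proposition}

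\begin{proof}
First let $A=A_{n,i}$.
Write $A^{(l)}=A_{n,i}^{(l)}$ and let $D_l=\wh{A^{(l)}}$, so that $D_n=\wh A$ and $\nor{D_l}\leq2$.
By the definition of a lift, $D_{l+1}-D_l$ is within $2\eps_l$ of $\wh{E_l}$, for an operator $E_l=0\oplus0\oplus Z_l$ on $\cH\otimes V_{l+1}$.
We have $P_n\wh{E_l}=\wh{E_l}P_n=0$.
If $A\in\N_n$ then every $A^{(l)}$ is nilpotent, and so every $E_l$ is zero.

Let $S=p_{n,i}(T)$.
As $p_{n,i}(0)=0$ we have $D_{n+i+1}=p_{n,i}(\wh t_{n+i+1})$.
Hence \eqref{eq:eps2} gives
\[
\nor{S-D_{n+i+1}}\leq2\Lambda(p_{n,i})\eps_{n+i+1}\leq\eps_n.
\]
The required estimates follow, because $\eps_n+\sum_{l\geq n}2\eps_l\leq5\eps_n$.

A general $A$ is a strong limit of operators $A_{n,i}$, which can be taken in $\N_n$ if $A\in\N_n$.
Let $S$ be a w*-cluster point of the corresponding operators $p_{n,i}(T)$.
The estimates pass to the limit, since $A\mapsto\wh A$ is normal and the norm is w*-lower semicontinuous.
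\end{proof}

\section{The bicommutant property}\label{S:bicom}

\begin{theorem}\label{T:bicom}
The operator $T$ satisfies $\{T\}'=\{T\}''=\W(T)$.
\end{theorem}

\begin{proof}
Let $X$ be a contraction that commutes with $T$, and hence with $\W(T)$.
Let $X_n$ be its compression to $\cH\otimes V_n$.
For a contraction $A\in\cC_n$ choose $S$ as in Proposition \ref{P:fields}.
Since $P_n$ commutes with $\wh A$, on $\cH\otimes V_n$ we have
\[
X_nA-AX_n=P_nX(\wh A-S)P_n-P_n(\wh A-S)XP_n.
\]
This has norm at most $10\eps_n$.
By Lemma \ref{L:dist} there is an $A_n\in\cC_n$ with $\nor{X_n-A_n}\leq10\gamma_n\eps_n$, and this tends to zero by \eqref{eq:eps1}.
In particular the $A_n$ are uniformly bounded.

Proposition \ref{P:fields} now gives a bounded sequence $(S_n)$ in $\W(T)$ such that $\nor{P_n(S_n-\wh{A_n})P_n}\to0$.
Thus $\nor{P_n(S_n-X)P_n}\to0$.
As the $P_n$ increase to $I$, the sequence $(S_n)$ converges to $X$ in the w*-topology.
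So $\{T\}'=\W(T)$.
This algebra is commutative, and therefore it also equals $\{T\}''$.
\end{proof}

\section{Invariant subspaces}\label{S:lat}

\subsection{Semicrossed products over $\bF_+^d$}

\begin{theorem}\label{T:lat}
The operator $T$ satisfies
\[
\Lat T=\Lat(\A\wt\B(\ell^2))=\{P\otimes I\mid P\in\Lat\A\}.
\]
\end{theorem}

\begin{proof}
The second equality holds because a projection that is invariant for $I\otimes\B(\ell^2)$ has the form $P\otimes I$.
Recall also that $T\in\A\wt\B(\ell^2)$, and that the $B_{l,i}$ span a w*-dense subspace of this algebra.
So fix unit vectors $x,y$ with $\sca{T^jx,y}=0$ for all $j\geq0$.
It suffices to show that $\sca{B_{l,i}x,y}=0$ for all $l$ and $i$.

By Proposition \ref{P:fields} we have $|\sca{\wh Ax,y}|\leq5\eps_m$ for every contraction $A\in\N_m$.
Since $P_m$ commutes with $\wh A$, it follows that
\begin{equation}\label{eq:small}
\varrho_m(P_mx,P_my)\leq5\eps_m+\nor{x-P_mx}\nor{y-P_my}\longrightarrow0\qquad\text{as }m\to\infty.
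\end{equation}

Next we propagate Proposition \ref{P:step}(iv) through the later steps.
For $\xi,\eta\in\cH\otimes V_{m+1}$, the sum $\varrho_m(\xi_-,\eta_-)+\varrho_m(\xi_+,\eta_+)$ is the supremum of $|\sca{(A_-\oplus A_+\oplus0)\xi,\eta}|$ over contractions $A_\pm\in\N_m$.
So Proposition \ref{P:step}(ii) gives
\begin{equation}\label{eq:split}
\varrho_m(\xi_-,\eta_-)+\varrho_m(\xi_+,\eta_+)\leq(1+\eps_m)\varrho_{m+1}(\xi,\eta)+\eps_m\nor{\xi}\nor{\eta}.
\end{equation}
Say that an operator $Q$ on $\cH\otimes V_m$ is \emph{$(\delta,C)$-dominated} if
\[
|\sca{Q\xi,\eta}|\leq\delta\nor{\xi}\nor{\eta}+C\varrho_m(\xi,\eta)\qquad\text{for all }\xi,\eta\in\cH\otimes V_m.
\]
In this case \eqref{eq:split} and the Cauchy-Schwarz inequality show that $Q\oplus Q\oplus0$ is $(\delta+C\eps_m,\,(1+\eps_m)C)$-dominated on $\cH\otimes V_{m+1}$.

Define $Q_n$ on $\cH\otimes V_{n+1}$ by $Q_n(\xi_-,\xi_+,\xi_0)=(0,B_n\xi_-,0)$.
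It is $(\eps_n,C_n)$-dominated, by Proposition \ref{P:step}(iv).
From \eqref{eq:eps2} we have
\[
\eps_n+2C_n\sum_{m>n}\eps_m\leq\eps_n+4C_n\eps_{n+1}\leq5\eps_n.
\]
Hence for every $m>n$ the restriction of $\wh{Q_n}$ to $\cH\otimes V_m$ is $(5\eps_n,2C_n)$-dominated.
Apply this to $P_mx$ and $P_my$, and let $m\to\infty$ with $n$ fixed.
By \eqref{eq:small} we obtain
\begin{equation}\label{eq:Q}
|\sca{\wh{Q_n}x,y}|\leq5\eps_n\qquad\text{for all }n.
\end{equation}

Finally, $\nor{\wh{Q_n}}=\nor{B_n}$.
The compression of $\wh{Q_n}$ to $\cH\otimes V_n$ is $B_n/2$, because $V_n$ is embedded diagonally.
So along the infinitely many $n$ with $(l_n,i_n)=(l,i)$, the operators $\wh{Q_n}$ converge weakly to $B_{l,i}/2$.
Now \eqref{eq:Q} gives $\sca{B_{l,i}x,y}=0$.
\end{proof}

Every maximal abelian selfadjoint algebra on a separable space is unitarily equivalent to some $L^\infty(\Omega)$ acting on $L^2(\Omega)$.
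Hence Theorem \ref{T:B} is proved.

\subsection{Attainable lattices}

Combining Proposition \ref{P:model} with Theorems \ref{T:bicom} and \ref{T:lat} gives the main result.

\begin{theorem}\label{T:csl}
Let $\cL$ be a commutative subspace lattice on a separable Hilbert space $\cH$.
Then there is a quasinilpotent $T\in\B(\cH\otimes\ell^2)$ with $\Lat T=\cL\otimes I$ and $\{T\}'=\{T\}''=\W(T)$.
Consequently $\Alg\Lat T=(\Alg\cL)\wt\B(\ell^2)$, and every invariant subspace of $T$ is hyperinvariant.
\end{theorem}

A \emph{valuation} on a lattice is a real function $v$ with $v(a\vee b)+v(a\wedge b)=v(a)+v(b)$.
If $v$ is strictly increasing then $d_v(a,b)=v(a\vee b)-v(a\wedge b)$ is a metric \cite[Chapter X]{Bir67}.

\begin{corollary}\label{C:val}
Let $L$ be a complete distributive lattice with at least two elements.
Suppose that it has a strictly increasing valuation $v$ that is continuous along monotone sequences, and that $(L,d_v)$ is separable.
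Then $L$ is isomorphic to the lattice of a quasinilpotent operator on $\ell^2$.
\end{corollary}

\begin{proof}
Normalize so that $v(0)=0$ and $v(1)=1$.
Then $v$ extends to a finitely additive measure on the Boolean algebra generated by $L$.
The metric completion of that algebra is a separable measure algebra, and it contains $L$ isometrically as a sublattice.
Suppose that $\sum_nd_v(a_n,a_{n+1})<\infty$ in $L$, and put $b_n=\bigvee_{i\geq n}a_i$.
Continuity of $v$ gives $d_v(a_n,b_n)\leq\sum_{i\geq n}d_v(a_i,a_{i+1})$ and $b_n\to\bigwedge_ib_i$.
So $L$ is closed in the measure algebra.
It is therefore a CSL, and Theorem \ref{T:csl} applies.
\end{proof}

Arveson \cite{Arv67} recovered an ergodic transformation from a nonselfadjoint algebra.
The same can now be done from the order on the invariant subspaces of one operator.

\begin{corollary}\label{C:conj}
To every non-singular automorphism $\theta$ of a standard probability space $\Omega$, without fixed points, one can assign a quasinilpotent operator $T_\theta$ with the following property.
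The lattices $\Lat T_\theta$ and $\Lat T_{\theta'}$ are order isomorphic if and only if $\theta$ and $\theta'$ are conjugate by a non-singular automorphism.
\end{corollary}

\begin{proof}
Let $\cL_\theta$ consist of the triples $(E,F,G)$ of measurable sets with $G\subseteq F\subseteq E$ and $\theta G\subseteq E$.
This is a CSL on $L^2(\Omega)\otimes\bC^3$.
Let $T_\theta$ be given by Theorem \ref{T:csl}.
Conjugate automorphisms clearly give isomorphic lattices.

For the converse note that $e_1=(\Omega,\emptyset,\emptyset)$ is the largest $e$ for which the interval $[0,e]$ is complemented.
Likewise $e_2=(\Omega,\Omega,\emptyset)$ is the largest $e\geq e_1$ for which $[e_1,e]$ is complemented.
So an isomorphism $\cL_\theta\to\cL_{\theta'}$ preserves $e_1$ and $e_2$.
The three coordinates of an element $a$ are read from $a\wedge e_1$, $(a\wedge e_2)\vee e_1$ and $a\vee e_2$.
Hence the isomorphism acts coordinatewise, by three automorphisms of the measure algebra.

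The least element with second coordinate $F$ is $(F,F,\emptyset)$, and the least element with third coordinate $G$ is $(G\cup\theta G,G,G)$.
So the three automorphisms are one and the same $\varphi$, and $\theta''=\varphi^{-1}\theta'\varphi$ satisfies $G\cup\theta G=G\cup\theta''G$ for all $G$.
There are no fixed points, so every set is a countable union of sets $G$ that are disjoint from $\theta G\cup\theta''G$.
For these sets $\theta G=\theta''G$, and thus $\theta=\theta''$.
\end{proof}

\begin{remark}
Neither the ampliation nor the commutativity can simply be omitted from Theorem \ref{T:csl}.
The trivial lattice on $\bC^2$ is not the lattice of a matrix.
Next let $\cL$ be the lattice of all subspaces of $\bC^2$.
If $\Lat T=\cL\otimes I$ then $T=S\oplus S$ for a non-scalar $S$, and the graph of $S$ is an invariant subspace outside $\cL\otimes I$.

Theorem \ref{T:B} also has no analogue in the Fock representation.
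Let $\mathfrak{B}$ be a w*-semicrossed product over $\bF_+^d$ of a uniformly bounded spatial action with capacity at least $2$, in the sense of \cite{BK17}.
Then $\mathfrak{B}\wt\B(\ell^2)$ is of the same kind, so all its w*-closed subspaces are reflexive by \cite[Theorem 5.2]{BK17}.
An operator $T$ with the same lattice would satisfy $\W(T)=\Alg\Lat T=\mathfrak{B}\wt\B(\ell^2)$, which is impossible since $\W(T)$ is commutative.
These obstructions concern equality of lattices.
We leave open whether every separably acting reflexive lattice is attainable up to order isomorphism.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Arv67} W. Arveson, \emph{Operator algebras and measure preserving automorphisms}, Acta Math. \textbf{118} (1967), 95--109.

\bibitem{Arv74} W. Arveson, \emph{Operator algebras and invariant subspaces}, Ann. of Math. (2) \textbf{100} (1974), 433--532.

\bibitem{Bad26} C. Badea, \emph{Quasinilpotent and quasidiagonal operators without invariant subspaces on real and complex Hilbert spaces}, arXiv:2612.11974 (2026).

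\bibitem{BD84} J. Barr\'ia and K.R. Davidson, \emph{Unicellular operators}, Trans. Amer. Math. Soc. \textbf{284} (1984), 229--246.

\bibitem{BK17} R.T. Bickerton and E.T.A. Kakariadis, \emph{Free multivariate w*-semicrossed products: reflexivity and the bicommutant property}, arXiv:1701.02564 (2017).

\bibitem{Bir67} G. Birkhoff, \emph{Lattice theory}, third edition, Amer. Math. Soc., 1967.

\bibitem{Cla26} Claude (Anthropic), preprint on the invariant subspace problem, Hexagon 2612.00240v1 (2026).

\bibitem{Dom81} Y. Domar, \emph{Translation invariant subspaces of weighted $l^p$ and $L^p$ spaces}, Math. Scand. \textbf{49} (1981), 133--144.

\bibitem{Don57} W.F. Donoghue, \emph{The lattice of invariant subspaces of a completely continuous quasi-nilpotent transformation}, Pacific J. Math. \textbf{7} (1957), 1031--1035.

\bibitem{HL80} K.J. Harrison and W.E. Longstaff, \emph{An invariant subspace lattice of order-type $\omega+\omega+1$}, Proc. Amer. Math. Soc. \textbf{79} (1980), 45--49.

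\bibitem{Her74} D.A. Herrero, \emph{Normal limits of nilpotent operators}, Indiana Univ. Math. J. \textbf{23} (1974), 1097--1108.

\bibitem{KL26} D. Kmita and C. Lizama, \emph{The invariant subspace problem for contractions of spectral radius one}, arXiv:2612.20257 (2026).

\bibitem{OAI26} OpenAI, \emph{Backward intertwiners and a transitive commutant}, preprint, github.com/openai/math (2026).

\bibitem{RR73} H. Radjavi and P. Rosenthal, \emph{Invariant subspaces}, Springer-Verlag, 1973.

\bibitem{Rok49} V.A. Rokhlin, \emph{On the fundamental ideas of measure theory}, Mat. Sbornik \textbf{25(67)} (1949), 107--150.

\bibitem{Ros70} P. Rosenthal, \emph{Examples of invariant subspace lattices}, Duke Math. J. \textbf{37} (1970), 103--112.

\bibitem{Str65} V. Strassen, \emph{The existence of probability measures with given marginals}, Ann. Math. Statist. \textbf{36} (1965), 423--439.

\bibitem{Tao26} T. Tao, \emph{A motivated explanation of the negative solution to the invariant subspace problem}, arXiv:2612.21477 (2026).

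\end{thebibliography}

\end{document}
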